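# Acyclicity and Memory Consistency in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chini and Saivasan decide whether a shared-memory history with $k$ writes is consistent in time $O^*(2^k)$, and call this optimal on the basis of the Exponential Time Hypothesis (ETH). The recent refutations of ETH remove their lower bound. They do not supply a faster algorithm, because consistency is a global acyclicity condition whose usual certificate has $\Theta(k\log k)$ bits.

We show that Boolean satisfiability together with a directed acyclicity constraint is solvable in deterministic subexponential time, even on dense digraphs. Consequently, consistency under SC, TSO, PSO and RMO is decidable in time $O^*(2^{o(k)})$ whenever each location is written by at most $\operatorname{polylog}k$ threads. It also follows that Directed Feedback Vertex Set on $n$ vertices is solvable in time $2^{o(n)}$. A separate argument breaks the $2^k$ barrier for all histories.

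## 1. Introduction

Logarithms are binary, $O^*$ hides factors polynomial in the input size, and all algorithms are deterministic.

### The problem

A *history* $h=(O,po,rf)$ consists of read and write events, a program order, and a relation giving the write that each read observes. A *store order* $co$ is a union of strict total orders, one on the writes to each location. Put $fr=rf^{-1};co$.

In the style of [1], an *acyclicity model* is a fixed finite list of axioms "$e$ is acyclic". Each $e$ is built by union and composition from $co$ and from relations on $O$ computable from $h$ in polynomial time. We assume that the axioms force $co$ to agree with $po$ on writes to the same location. A history is *consistent* if some store order satisfies all axioms.

The framework of Chini and Saivasan [2] is the case of two axioms,
$$H_1\cup co\cup fr\ \text{ is acyclic},\qquad H_2\cup co\cup fr\ \text{ is acyclic}. \tag{1}$$
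Here $H_1$ consists of $rf$ and same-location program order, and $H_2$ consists of the parts of $po$ and $rf$ that the model preserves. This covers SC, TSO and PSO. For RMO one removes read–read pairs from $H_1$ and adds a test that does not involve $co$.

### Previous results

Consistency is NP-complete already for SC [3]. In terms of the number $k$ of writes, the best bound we know of is the $O^*(2^k)$ algorithm of [2]. That paper also excludes time $O^*(2^{o(k)})$ under ETH, using histories with only two writes per location. The polynomial algorithms for a fixed total number of threads [4, 5] are incomparable with these bounds.

In October 2026, OpenAI [6] and Claude (Anthropic) [7] announced subexponential algorithms for 3-SAT. The reported rate for $m$ clauses is $2^{O(m/\sqrt{\log m})}$. Encoding acyclicity by timestamps takes $\Omega(k\log k)$ variables, so this rate does not even recover $2^k$.

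Global constraints have been identified as an obstacle to applying the new algorithms [8]. The obstacle has since been overcome for Hamiltonicity [9, 10] and for undirected feedback vertex sets [11]. We know of no such result for directed acyclicity. For Directed Feedback Vertex Set, the best bound we know of is Razgon's $O^*(1.9977^n)$ [12].

### New results

**Theorem 1.** Let $D$ be a digraph with at most $n$ vertices. Let $\Phi$ be a Boolean circuit with at most $n$ gates of fan-in two and one input per vertex. In time
$$2^{O(n/(\log n)^{1/50})}$$
one can decide whether $\Phi$ accepts some vertex set $X$ for which $D[X]$ is acyclic.

The number of arcs is unrestricted.

**Corollary 2.** Directed Feedback Vertex Set on $n$ vertices is solvable in time $2^{o(n)}$. The following are solvable in time $O^*(2^{o(m)})$:

- Feedback Arc Set on $m$ arcs;
- Directed Vertex-Disjoint Paths on $m$ arcs, with any number of terminal pairs;
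- finding a linear order that satisfies a size-$m$ circuit whose inputs are comparisons "$u<v$". This includes Betweenness and Cyclic Ordering with $m$ constraints.

For a location $x$, let $k_x$ be its number of writes. Let $p_x$ be the least number of $po$-chains covering these writes. The writes of one thread form a chain.

**Theorem 3.** For every acyclicity model, consistency is decidable in time
$$O^*\!\left(2^{O(B/(\log k)^{1/60})}\right),\qquad B=\sum_x k_x\log(2p_x).$$
In particular, the time is $O^*(2^{o(k)})$ if every location is written by at most $\operatorname{polylog}k$ threads, or even by at most $2^{(\log k)^{1/61}}$ threads.

The numbers of threads, reads, locations and writes per location are unrestricted. The class covered contains the lower-bound instances of [2].

**Theorem 4.** For every model in the framework of [2], including SC, TSO, PSO and RMO, consistency of an arbitrary history is decidable in time $O^*(1.9998^k)$.

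We do not obtain $2^{o(k)}$ with arbitrarily many writers per location, and we leave that case open. The bounds are asymptotic, and the constants are not optimized.

### Method

We cut a topological order into $t=2^s$ blocks and guess each vertex's block. One "judge" per block checks that the block is acyclic. The contraction technique of [6, 7] saves a factor of about $\sqrt s$ on communication with $t$ judges. Naming the members of the blocks costs $s$ bits per vertex, which is too much.

Our main step reduces this cost to $O(\log s)$ bits per vertex. We first show that only $\operatorname{poly}(s)$ arcs per vertex need to be tracked. A block then falls into pieces that can either be checked locally or be described cheaply to its judge. The local checks are spread over $n^{\Omega(1)}$ players, so a separate contraction handles them with a much larger saving.

We repeatedly use the bound $\sum_{i\le a}\binom Ni\le(eN/a)^a$ for $0<a\le N$.

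## 2. Splitting a network

This section is a form of the contraction principle of [6, 7], and we claim no credit for it. We need an identity rather than only a running time, so we prove it in full. Our results therefore do not rely on those preprints.

A *network* consists of players and wires. Each wire has two ends, each held by a player. An assignment $b$ gives a bit to every wire end, and $b_P$ is its restriction to the ends held by a set $P$ of players. Let $\mathrm{Eq}(b)$ be $1$ if the two ends of every wire agree, and $0$ otherwise. If each player $u$ has a rational table $f_u$, the *value* of the network is
$$\sum_b\mathrm{Eq}(b)\prod_u f_u(b_u).$$

**Lemma 5.** Let $d$ be sufficiently large, $1\le s\le d^{1/5}$, $T=2^d$ and $\ell\ge T^2$. Put
$$m=T\ell,\qquad \eta=s(s+\log d)\sqrt{(\log d)/d}.$$
Every network with $T$ players, each holding at most $\ell$ ends, satisfies an identity
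$$\mathrm{Eq}(b)=\sum_\tau\ \prod_{P\in\mathcal P_\tau}E_{\tau,P}(b_P)$$
with $2^{O(\eta m)}$ terms, where each $\mathcal P_\tau$ partitions the players into $2^s$ equal parts. The rational tables $E_{\tau,P}$ can be computed in time $2^{O(\eta m+m/2^s)}$.

**Proof.** *Making the network complete.* Orient the wires. For each ordered pair of players, route its wires through the $T$ players in round-robin order, with the relay copying the bit. Every ordered pair now carries at most $2(\ell/T+T)\le4\ell/T$ wires. Add wires with constant ends so that all ordered pairs carry the same number. The total is $M\le4m$.

An identity for this network gives one for the original network: give the two ends at each relay the same bit, and sum over that bit inside the relay's part. A part holds $O(m/2^s)$ ends, so this is within the time bound.

Identify the players with $\mathbb F_2^d$ and write bits as $\pm1$. Let $e=(g,h,u)$ be the $h$-th wire from $u+g$ to $u$. Call the sender's bit $x_{g,h}(u+g)$ and the receiver's bit $y_e$. Then
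$$\mathrm{Eq}=\prod_{e=(g,h,u)}\tfrac12\bigl(1+y_e\,x_{g,h}(u+g)\bigr).$$

*Replacing long shifts by short ones.* Put $c=\lceil2\sqrt{d\ln d}\rceil$. Let $\mathsf S_w$ be the operator $(\mathsf S_wx)(u)=x(u+w)$, let $|w|$ be the Hamming weight, and let $\mathbf e_i$ be the unit vectors.

Choose a polynomial $q_g$ of degree at most $c$ with $q_g(a)=(-1)^{(|g|-a)/2}$ for all integers $a\in[-c,c]$ congruent to $|g|$ modulo $2$. There are at most $c+1$ such integers. Expand
$$q_g\Bigl(\sum_{i:g_i=1}\mathsf S_{\mathbf e_i}\Bigr)=\sum_{|w|\le c}a_{g,w}\mathsf S_w .$$
This operator agrees with $\mathsf S_g$ on every character $\chi$ with $|\sum_{i:g_i=1}\chi(\mathbf e_i)|\le c$. By Hoeffding's inequality, at most a $2/d^2$ fraction of the characters are exceptions.

Consider the sums $\sum_u\chi(u)x_{g,h}(u)$, for all $g,h$ and all $\chi$ exceptional for $g$. There are at most $2M/d^2$ of them, each an integer in $[-T,T]$. Use them as the digits of an integer $\sigma(x)$ in balanced base $2T+1$. Then $\sigma$ is an integer linear form in $x$, with values in $[-H,H]$ for some $H=2^{O(m/d)}$. By Fourier inversion there are computable rationals $\zeta_e(z)$ such that
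$$x_{g,h}(u+g)=\zeta_e(\sigma(x))+\sum_{|w|\le c}a_{g,w}\,x_{g,h}(u+w). \tag{2}$$

Inverting a Vandermonde matrix gives rationals $\gamma_{z,\xi}$ with
$$[\sigma(x)=z]=\sum_{\xi=1}^{2H+1}\gamma_{z,\xi}\,\xi^{\sigma(x)}. \tag{3}$$
Since $\sigma$ is linear, each $\xi^{\sigma(x)}$ is a product of one factor per player.

*Interpolation.* Choose $J=\lfloor d/s\rfloor$ disjoint sets $I_1,\dots,I_J$ of $s$ coordinates. Let $p_w(\lambda)$ be the product of $1-\lambda/j$ over all $j$ such that $w$ is nonzero on $I_j$. Define
$$Z_z(\lambda)=\prod_{e=(g,h,u)}\tfrac12\Bigl(1+y_e\zeta_e(z)+y_e\sum_{|w|\le c}a_{g,w}\,p_w(\lambda)\,x_{g,h}(u+w)\Bigr).$$
Its degree in $\lambda$ is at most $cM$. By (2),
$$\mathrm{Eq}=\sum_z[\sigma(x)=z]\,Z_z(0).$$

Put $r=\lfloor cM/J\rfloor+1$, so that $Jr>cM$. A polynomial $Z$ of degree at most $cM$ is determined by its residues modulo $(\lambda-j)^r$ for $j=1,\dots,J$. Hence $Z(0)=\sum_j\phi_j(Z)$ for linear functionals $\phi_j$ that vanish on multiples of $(\lambda-j)^r$. Each $\phi_j$ is a rational combination of the evaluations at $0,\dots,cM$.

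Fix $j$, and partition the players by their coordinates in $I_j$. Write the factor of $e$ in $Z_z$ as
$$A_e+\sum_{P\not\ni u}y_eB_{e,P}.$$
Here $A_e$ involves only bits held in the receiver's part, and $B_{e,P}$ only bits held in $P$. Every $B_{e,P}$ is divisible by $\lambda-j$.

Expand the product over $e$. The functional $\phi_j$ kills every term with at least $r$ factors of type $B$. The number of remaining terms is at most
$$\sum_{i\le cM/J}\binom{2^sM}{i}\le(e2^sJ/c)^{cM/J}=2^{O(\eta m)}.$$
At each evaluation point, each remaining term is a product of one function per part. Multiplying by (3) and summing over $z,\xi,j$ and the evaluation points gives the identity.

All coefficients come from linear systems whose size and bit length are polynomial in $H$ and $m$. Since $m\ge8^d$, this is $2^{O(m/d)}\le 2^{O(\eta m)}$. The bounds on the number of terms and on the time follow. ∎

**Lemma 6.** Let $d$ be sufficiently large and $m\ge8^d$. Suppose a network has at most $m$ wire ends and no player holds more than $m/2^d$. Its value can be computed in time $2^{O(m(\log d)^3/\sqrt d)}$ times a polynomial in the size of its tables.

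**Proof.** Merge the players into $2^d$ players, always adding to the currently lightest one. Each then holds at most $2m/2^d$ ends. Apply Lemma 5 with $s=\lceil\log d\rceil$. For each term, the sum over $b$ is a product of $2^s$ sums, each over $2^{O(m/d)}$ assignments. ∎

## 3. Sparsifying order constraints

Let $D$ be a digraph on a set $V$ of $n$ vertices. Let $s\ge2$ and $t=2^s\le n$. For $X\subseteq V$, a labeling $x:X\to[t]$ is *monotone* if $x(u)\le x(v)$ for every arc $uv$ of $D[X]$.

Given $\alpha,\beta:V\to[t]$, call an arc $uv$ *tracked* if $\alpha(u)>\beta(v)$. If $\beta\le x\le\alpha$ on $X$, then every untracked arc within $X$ automatically has $x(u)\le x(v)$.

**Lemma 7.** In time $O^*(2^{O(n\log s/s)})$ one can list $2^{O(n\log s/s)}$ pairs $(\alpha,\beta)$ such that:

1. for each pair, every vertex meets at most $2s^3$ tracked arcs;
2. every monotone labeling $x$, on any set $X$, satisfies $\beta\le x\le\alpha$ on $X$ for some listed pair.

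The degree must be polynomial in $\log t$ rather than in $t$. To achieve this we apply the Kleitman–Winston container procedure [13] once per level of a binary search.

**Proof.** Form a bipartite graph with copies $v^+,v^-$ of each vertex and an edge $u^+v^-$ for each arc $uv$. Each copy will walk from the root to a leaf of the complete binary tree with leaves $1,\dots,t$. We first describe the walks for a given monotone labeling $x$.

At the current level, let $\Gamma$ consist of the edges whose two ends are at the same tree node. For each copy, let $\theta$ be the largest leaf in the left subtree of its node. Put
$$I=\{u^+:u\in X,\ x(u)>\theta\}\ \cup\ \{v^-:v\in X,\ x(v)\le\theta\}.$$
By monotonicity, $I$ is independent in $\Gamma$.

Start with $C$ equal to the set of all $2n$ copies. While $\Gamma[C]$ has a vertex of degree at least $s^2$, take the first one in a fixed order. If it is in $I$, put it in a set $F$ and delete its neighbors from $C$. Otherwise delete the vertex itself.

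At the end $I\subseteq C$, the graph $\Gamma[C]$ has maximum degree below $s^2$, and $|F|\le2n/s^2$. Running the procedure with $F$ in place of $I$ gives the same $C$.

Move $u^+$ right if $u^+\in C$, and left otherwise. Move $v^-$ left if $v^-\in C$, and right otherwise. After $s$ levels, let $\alpha(v)$ and $\beta(v)$ be the leaves reached by $v^+$ and $v^-$.

The algorithm does not know $x$. It runs this process for every sequence of $s$ sets $F$ of size at most $2n/s^2$. There are $2^{O(n\log s/s)}$ such sequences.

For property 1, suppose $uv$ is tracked. At the node where their walks separate, $u^+$ went right and $v^-$ went left. So $u^+v^-$ is an edge of $\Gamma[C]$ at that level. Each copy meets fewer than $s\cdot s^2$ such edges.

For property 2, take the sequence defined by $x$, and suppose $x(u)>\alpha(u)$. At the node where the paths to these two leaves separate, $x(u)>\theta$ and $u^+$ went left. But $u^+\in I\subseteq C$, so it went right, a contradiction. The proof that $\beta\le x$ is symmetric. ∎

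## 4. Proof of Theorem 1

Add isolated vertices so that $|V|=n$, and assume $n$ is large. Set
$$d=\lfloor\tfrac14\log n\rfloor,\quad T=2^d,\quad s=\lfloor d^{1/24}\rfloor,\quad t=2^s,\quad \Delta=2s^3,\quad R=s^2\Delta.$$
For a pair $(\alpha,\beta)$ from Lemma 7, let $G$ be the simple undirected graph underlying the tracked arcs. Its maximum degree is at most $\Delta$.

### 4.1 Certificates

A *certificate* consists of a set $X$ accepted by $\Phi$, a labeling $x:X\to[t]$, and a partition of $X$ into *pieces*. Each piece is connected in $G$, has at most $R$ vertices, and has a single label. A piece is either *private* or *reported*, and a reported piece has a distinguished vertex, its *root*. We require:

- **(C1)** $\beta\le x\le\alpha$ on $X$, and $x(u)\le x(v)$ for every tracked arc $uv$ within $X$.
- **(C2)** If $K$ is private with label $i$, then $D[K]$ is acyclic, and $\beta(v)<i<\alpha(v)$ for all $v\in K$. Moreover, no $G$-neighbor of $K$ in $X\setminus K$ has label $i$.
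- **(C3)** For each $i$, the union of the reported pieces with label $i$ induces an acyclic subgraph of $D$.

**Lemma 8.** In any certificate, $D[X]$ is acyclic.

**Proof.** By (C1), $x$ is monotone, so all vertices of a cycle have the same label $i$.

An untracked arc $uv$ of the cycle satisfies $i\le\alpha(u)\le\beta(v)\le i$. By (C2), neither of its ends is in a private piece. A tracked arc of the cycle with one end in a private piece has both ends there, again by (C2).

So the cycle lies in one private piece, or entirely in reported pieces with label $i$. This contradicts (C2) or (C3). ∎

### 4.2 Short messages

Split $V$ into $T$ *groups* of at most $\lceil n/T\rceil$ vertices. Let
$$\mathcal A_0=\{(v,\alpha(v)),(v,\beta(v)):v\in V\}.$$
Call a label *heavy* if it occurs in more than $n/\sqrt t$ pairs of $\mathcal A_0$. There are at most $2\sqrt t$ heavy labels. Given $Y\subseteq V\times[t]$, let $\mathcal A$ consist of $Y$ and the pairs of $\mathcal A_0$ whose label is not heavy.

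A certificate *fits* $Y$ if the pair (root, label) of every reported piece lies in $\mathcal A$. In that case each $(v,i)\in\mathcal A$ receives a codeword:

- If $v$ is not the root of a reported piece with label $i$, the codeword is $0$.
- Otherwise it is $1$ followed by a depth-first traversal of that piece $K$ from $v$. Each step is recorded as a neighbor's index in $G$ or as a return symbol. This is self-delimiting and takes $O(|K|\log s)$ bits.

The *message* $\mu(U,i)$ is the concatenation, in a fixed order, of the codewords of all $(v,i)\in\mathcal A$ with $v$ in the group $U$.

**Lemma 9.** On a yes-instance there are a listed pair $(\alpha,\beta)$, a set $Y$ with $|Y|\le3n/s^2$, and a certificate fitting $Y$, such that for an absolute constant $C_0$ and all $U,i$,
$$\sum_{U',i'}|\mu(U',i')|\le C_0n\log s,\qquad \sum_{U'}|\mu(U',i)|\le\frac{C_0n}{\sqrt t},\qquad \sum_{i'}|\mu(U,i')|\le\frac{C_0s^6n}{T}. \tag{4}$$

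**Proof.** Take a solution $X$. Cut a topological order of $D[X]$ into $t$ consecutive blocks of at most $\lceil n/t\rceil$ vertices, and let $x$ give the block number. Choose $(\alpha,\beta)$ for $x$ by Lemma 7. Consider the components of the subgraph of $G$ induced by block $i$.

A component with fewer than $s^2$ vertices becomes one piece. If it has a vertex $v$ with $i\in\{\alpha(v),\beta(v)\}$, report it with root $v$. Otherwise make it private.

In a larger component, take a rooted spanning tree. Repeatedly cut off the subtree of a lowest vertex whose subtree has at least $s^2$ vertices. Such a subtree has at most $1+\Delta(s^2-1)\le R$ vertices. Any final remainder is one more piece. Report all these pieces, with arbitrary roots. There are at most $2n/s^2$ of them over all blocks.

Conditions (C1)–(C3) hold by construction. Let $Y$ contain the (root, label) pairs of the reported pieces that come from large components or have heavy labels. Then the certificate fits $Y$, and
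$$|Y|\le 2n/s^2+2\sqrt t\,\lceil n/t\rceil\le3n/s^2.$$

Each vertex occurs in at most three pairs of $\mathcal A$. The pieces are disjoint and have at most $R=2s^5$ vertices. These facts give the first and third bounds in (4). Each label occurs in at most $n/\sqrt t+\lceil n/t\rceil$ pairs, and its pieces take $O((n/t)\log s)$ bits. This gives the second bound. ∎

### 4.3 The network

The algorithm enumerates all listed pairs $(\alpha,\beta)$, all $Y$ with $|Y|\le3n/s^2$, and all tables of message lengths satisfying (4). The number of guesses is
$$2^{O(n\log s/s)}\cdot2^{O(n/s)}\cdot2^{O(Tt\log n)}=2^{O(n\log s/s)}.$$
For each guess it builds a network whose players are the $T$ groups and $t$ *judges*.

The *record* of a vertex $v$ says whether $v\in X$. If so, it also gives a label, a connected set $K_v\ni v$ of at most $R$ vertices, the status private or reported, and the root in $K_v$ if there is one. Using a traversal from $v$, a record takes $O(s^6)$ bits.

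There are three kinds of wires.

- For each edge $uv$ of $G$, wires between the groups of $u$ and $v$ carry both records.
- Add copy gates so that $\Phi$ has bounded fan-out, and spread its $O(n)$ gates evenly over the groups. Each input belongs to the group of its vertex. Each circuit wire is a network wire.
- Wires from group $U$ to judge $i$, as many as the guessed length, carry $\mu(U,i)$.

All tables are $0/1$-valued. A group accepts if there are records for its vertices and values for its gates that agree with its wires and pass these tests:

1. Its gates are evaluated correctly, and the output of $\Phi$ is $1$ if the group holds it.
2. If $v\in X$ is one of its vertices and $u\in K_v$ is a $G$-neighbor of $v$, then $u\in X$ and $u$ has the same label, piece, status and root.
3. Conditions (C1) and (C2) hold at each of its vertices, and the (root, label) pair of each reported piece in its records lies in $\mathcal A$.
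4. Its outgoing messages are the ones determined by its records.

Judge $i$ decodes its messages, and accepts if the union of the pieces described induces an acyclic subgraph of $D$.

Since each $K_v$ is connected, test 2 implies $K_u=K_v$ for all $u\in K_v$. So the sets $K_v$ partition $X$. The network therefore has positive value exactly when there is a certificate that fits $Y$ and has the guessed message lengths. By Lemmas 8 and 9, this happens for some guess exactly on yes-instances.

### 4.4 Evaluating the network

A group holds $O(s^9n/T)$ wire ends, and a judge holds $O(n/\sqrt t)$. So all tables can be computed by exhaustive search in time $2^{O(n/s)}$.

Apply Lemma 5 to the wires between groups only, with our $d$ and $s$ and with $\ell=\Theta(s^9n/T)\ge T^2$. Here $m=\Theta(s^9n)$. Since $\sqrt d\ge s^{12}$,
$$\eta m+m/2^s=O\bigl(n\sqrt{\log d}/s\bigr)=O(n\log s/s).$$

Fix a term $\tau$. For each part $P$, multiply $E_{\tau,P}$ by the tables of the groups in $P$, and sum over their ends of the wires between groups. The result is a table depending only on the messages sent by $P$. It is computed in time $2^{O(n\log s/s)}$.

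The contribution of $\tau$ is now the value of a network of $t$ parts and $t$ judges. By (4), this network has $O(n\log s)$ ends, and each player holds
$$O(s^6n/t+n/\sqrt t)\le n/2^{\lfloor s/3\rfloor}$$
of them. Lemma 6, with $\lfloor s/3\rfloor$ in place of $d$, evaluates it in time $2^{O(n(\log s)^4/\sqrt s)}$.

This bound also absorbs the numbers of guesses and terms. Since $s=\Theta((\log n)^{1/24})$, it is $2^{O(n/(\log n)^{1/50})}$. ∎

## 5. Applications

Theorem 1 also allows any number of *mandatory* vertices, which must lie in $X$ and do not count towards $n$. Reject if they induce a cycle. Otherwise keep only the other, *optional*, vertices, and add an arc $uv$ whenever there is a nonempty path from $u$ to $v$ whose interior is mandatory. This may create loops, which Theorem 1 permits. An optional arc is modeled by subdividing it with an optional vertex.

### Proof of Corollary 2

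Cardinality thresholds have linear-size circuits. This gives Directed Feedback Vertex Set. Making all arcs optional gives Feedback Arc Set.

For ordering constraints, introduce optional arcs $uv$ and $vu$ for every compared pair. Require that exactly one is chosen, and feed the choices to the given circuit. An acyclic choice extends to a linear order.

For disjoint paths with distinct terminals $(s_i,t_i)$, make all arcs optional. The circuit requires the chosen arcs to give (in-degree, out-degree) equal to $(0,1)$ at each $s_i$, to $(1,0)$ at each $t_i$, and to $(0,0)$ or $(1,1)$ elsewhere. Add mandatory arcs $t_is_{i+1}$, which do not count towards these degrees. In an acyclic solution, the chosen path from $s_i$ ends at some $t_j$ with $j\ge i$. The map $i\mapsto j$ is a permutation, so it is the identity. Conversely, a correct linkage together with the added arcs forms a single path, which is acyclic.

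In each case a solution can be found by fixing the choices one at a time. ∎

### Proof of Theorem 3

*Guessing windows.* Compute a minimum chain cover of the writes to each location, and put $L=\lceil\log k\rceil$. Cut the unknown store order on $x$ into consecutive *windows* of $p_xL$ writes, possibly followed by one shorter window.

The store order extends every chain. So the sequence of windows is determined by how many writes each full window takes from each chain. A full window has at most $\binom{p_xL+p_x}{p_x}\le(e(L+1))^{p_x}$ possibilities. In total there are at most
$$(e(L+1))^{k/L}=2^{O(k\log\log k/\log k)}$$
possibilities, and we try them all.

*A gadget for $co$.* Take a window of $w$ writes and pad it with dummy lines to a power of two. A Beneš network [14] with $O(w\log w)$ two-by-two switches realizes every permutation $\pi$ of these lines. Each switch consists of four optional arcs, of which either the straight pair or the crossed pair is chosen.

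Take one forward copy and one reversed copy of the network, with the same switch settings. Join position $i$ at the end of the forward copy to position $j$ at the start of the reversed copy whenever $i<j$. There is then a path from the entry of write $a$ to the exit of write $b$ exactly when $\pi(a)<\pi(b)$.

Also join the entry of $a$ to the exit of $b$ whenever $a$ lies in an earlier window of the same location. The resulting gadget is acyclic. As the settings vary, its entry-to-exit reachability relation ranges over exactly the store orders with the guessed windows. It has $O(B\log\log k)$ switches.

*The axioms.* Write each axiom's expression as a union of compositions $r_1;\dots;r_q$, where each $r_i$ is $co$ or a known relation. Take a main copy of $O$ for the axiom. For each composition, add a sequence of $q-1$ fresh copies of $O$, leading from the main copy back to itself. Join consecutive copies by the arcs of the known relation $r_i$, or by a fresh copy of the gadget if $r_i=co$.

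Every cycle of this digraph passes through the main copy. So the digraph is acyclic exactly when the axiom holds. Take the disjoint union over all axioms.

The model is fixed, so there are $O(1)$ gadget copies. A linear-size circuit checks that all switches are set legally and that their copies agree. Apply Theorem 1 with $n=\Theta(B\log\log k)$. Since $B\ge k$, the total exponent is
$$O\bigl(B\log\log k/(\log k)^{1/50}\bigr)=O\bigl(B/(\log k)^{1/60}\bigr).\qquad∎$$

## 6. All histories: proof of Theorem 4

We use the following equivalence from [2, Section 4], which also covers RMO. Some store order satisfies (1) if and only if some total order $tw$ on all writes makes both graphs $H_i\cup tw\cup fr$ acyclic. Here $fr$ is defined from the same-location pairs of $tw$.

### 6.1 A scheduling problem

Enumerate the store orders of all locations with at most three writes. If these locations have $k'$ writes in total, there are at most $6^{k'/3}\le1.82^{k'}$ choices. Add the resulting $co$ and $fr$ arcs to $H_1$ and $H_2$, and discard the choice if either graph is cyclic.

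Let $W$ be the set of the remaining $\kappa=k-k'$ writes. We seek a total order $<$ on $W$ that, together with its $fr$ arcs, keeps both graphs acyclic. It suffices to decide this in time $O^*(1.9998^\kappa)$.

For $b\in W$, let $P(b)$ be the set of writes in $W$ with a nonempty path to $b$ in $H_1$ or in $H_2$. Let $R(b)$ be the set of those with such a path to a read of $b$. The order $<$ is as required exactly when:

1. every member of $P(c)$ precedes $c$;
2. if $b<c$ are on the same location, every member of $R(b)$ precedes $c$.

A violation of either condition closes a cycle. Conversely, any cycle uses a new arc and hence meets $W$. Split it at its vertices in $W$. Each segment is a $<$-arc, an $H_i$-path, or an $H_i$-path followed by an $fr$-arc. Under conditions 1 and 2 every segment goes upward in $<$, which is impossible.

By condition 2, any $a\in R(b)\setminus\{b\}$ on the location of $b$ must precede $b$. Add all such $a$ to $P(b)$, and put $Q(b)=(P(b)\cup R(b))\setminus\{b\}$.

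A *state* is the set $S$ of writes scheduled so far. A write $b$ is *ready* if $Q(b)\subseteq S$, and *open* if it is in $S$ but not ready. A location is *free* if it has no open write. Conditions 1 and 2 say that $c\notin S$ may be appended exactly when $P(c)\subseteq S$ and its location is free. In particular, a reachable state has at most one open write per location.

If $c\notin S$ is ready and its location is free, it is safe to append $c$ at once. Indeed, moving $c$ to the front of any legal completion creates no new open write at any step. *Saturating* a state means applying this rule, in a fixed order, until it no longer applies.

The algorithm starts from the saturation of $\emptyset$. From each state reached, it tries every legal append followed by saturation, and it accepts if it reaches $W$. It remains to show that at most $1.9998^\kappa$ saturated states are reached.

### 6.2 Counting the states

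A *conflict* is a set $\{b,b',a,a'\}$, where $b\ne b'$ are on the same location, $a\in Q(b)$ and $a'\in Q(b')$.

Each conflict excludes a membership pattern on its at most four elements. If $a,a'\notin\{b,b'\}$, a reachable state cannot contain $b,b'$ while omitting $a,a'$. If $a=b'$, then $b'\in P(b)$, so it cannot contain $b$ while omitting $b'$. The case $a'=b$ is symmetric.

Take a maximal family of disjoint conflicts. If it has at least $\kappa/500$ members, the number of states is at most
$$2^\kappa(15/16)^{\kappa/500}\le1.9998^\kappa.$$

Otherwise its union $Z$ has $|Z|<0.008\kappa$. Call $b\in W\setminus Z$ *simple* if $Q(b)\subseteq Z$. By maximality, each location has at most one write outside $Z$ that is not simple. Every remaining location has $k_x\ge4$, so $\lfloor(k_x-1)/3\rfloor\ge k_x/6$. We can therefore fix at least $\kappa/6-|Z|$ disjoint triples, each consisting of simple writes to one location.

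For each saturated state $S$ that is reached, fix a sequence of appends by which the algorithm reached it. For a ready write $b$, let $\rho(b)$ be the position in this sequence of the last member of $Q(b)$, or $0$ if $Q(b)$ is empty.

**Claim.** Let $b,c$ be ready writes on the same location, with $\rho(b)\le\rho(c)$. If $c\in S$, then $b\in S$.

Consider the first moment at which $c$ is both scheduled and ready. Earlier writes to its location were ready when $c$ was appended, and no later write to it can have been appended yet. So the location is free, and $b$ is ready. Saturation appends only ready writes and keeps the location free. Thus $b$ is scheduled by the end of that saturation, which proves the claim.

Now fix $S\cap Z$. This determines which simple writes are ready. From each triple select two writes $b,c$ that are both ready or both not ready.

If neither is ready, they cannot both be in $S$. If both are ready, put $y_z=2^{\text{position of }z}$ for $z\in S\cap Z$, and consider the nonzero number
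$$\frac12+\sum_{z\in Q(c)}y_z-\sum_{z\in Q(b)}y_z. \tag{5}$$
If it is positive then $\rho(b)\le\rho(c)$, and if it is negative then $\rho(c)\le\rho(b)$. By the claim, its sign excludes one of the four membership patterns of $b,c$.

The expressions (5) are at most $\kappa/3$ affine functions of at most $0.008\kappa$ real variables. An arrangement of $N$ hyperplanes in $\mathbb R^r$ has at most $\sum_{i\le r}\binom Ni$ regions. So there are at most $(e/0.024)^{0.008\kappa}$ sign vectors.

Given $S\cap Z$ and the sign vector, each triple loses a quarter of its membership patterns. The number of states is therefore at most
$$2^\kappa\,(3/4)^{(1/6-0.008)\kappa}\,(e/0.024)^{0.008\kappa}\le1.99^\kappa.\qquad∎$$
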